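\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\red}{\mathrm{red}}
\newcommand{\blue}{\mathrm{blue}}

\title{Alternating Paths of Optimal Length Exist}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Take $n$ red and $n$ blue points in convex position. An alternating path is a non-crossing polygonal path on some of these points whose vertices alternate in color. A separated matching is a set of disjoint red--blue segments that can be stabbed by one line.

We prove that there is always a separated matching with at least $(2-\sqrt2)n$ edges, and hence an alternating path with at least $(4-2\sqrt2)n$ vertices. Both constants match the known upper bounds, which settles a question of Erd\H{o}s asymptotically. The best previous lower bounds were $(1/2+\eps)n$ and $(1+\eps)n$, for a very small $\eps>0$. More generally, $r$ red and $b$ blue points admit a separated matching with at least $r+b-\sqrt{r^2+b^2}$ edges, and this is asymptotically optimal for every ratio $r:b$. We also solve the monochromatic version for every ratio. Finally, the same method shows that the zero-rate threshold of binary codes for adversarial deletions is exactly $\sqrt2-1$.
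\end{abstract}

\section{Introduction}

How well can a two-colored circular sequence be folded onto itself? This question has come up both in discrete geometry and in the study of words. Erd\H{o}s asked for the length of the longest non-crossing alternating path that is guaranteed on $n$ red and $n$ blue points in convex position~\cite[p.~409]{BMP}. Lyngs{\o} and Pedersen~\cite{LP}, motivated by protein folding, asked for long antipalindromic subsequences of balanced circular words, and M\"ullner and Ryzhikov~\cite{MR} considered palindromic ones. The word problems are also known as the \emph{necklace folding problems}~\cite{CBKL}.

For all three questions, a simple argument covers half of the points. Mulzer and Valtr~\cite{MV} showed that a slightly larger fraction can always be covered. Cs\'oka, Bl\'azsik, Kir\'aly, and Lenger~\cite{CBKL} showed that no fraction above $2-\sqrt2\approx0.5858$ can be guaranteed. We prove that $2-\sqrt2$ is the right answer.

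\subsection{The geometric setting}

Throughout, $P$ consists of $N=r+b$ points $p_1,\dots,p_N$ in convex position, listed clockwise, of which $r\ge1$ are red and $b\ge1$ are blue. We extend the numbering to all integers by $p_{i+N}=p_i$. An \emph{edge} is a segment between two points of $P$, and a \emph{run} is a maximal sequence of consecutive points of one color. An \emph{alternating path} is a polygonal path with vertices in $P$ that does not intersect itself and in which consecutive vertices differ in color.

A \emph{separated matching} is a set of pairwise disjoint edges that are all met by one line. If a line meets three disjoint edges, then the middle one separates the other two. Hence, the separated matchings are exactly the sets $\{p_{i_1}p_{j_1},\dots,p_{i_m}p_{j_m}\}$ with
\begin{equation}\label{eq:nested}
i_1<i_2<\dots<i_m<j_m<\dots<j_2<j_1<i_1+N .
\end{equation}
A separated matching is \emph{bichromatic} if each edge joins points of different colors, and \emph{monochromatic} if each edge joins points of the same color.

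\subsection{Previous results}

Paths and matchings are linked by an observation of Kyn\v{c}l, Pach, and T\'oth~\cite[Section~3]{KPT}: order the edges along the stabbing line, and join the blue end of each edge to the red end of the next.

\begin{lemma}\label{lem:path}
A separated bichromatic matching with $m$ edges extends to an alternating path with $2m$ vertices.
\end{lemma}

Write $l(n)$ for the number of vertices of a longest alternating path, minimized over all sets $P$ with $r=b=n$. Erd\H{o}s conjectured that $l(n)=3n/2+o(n)$. This was refuted by Abellanas, Garc\'ia, Hurtado, and Tejel~\cite{AGHT} and by Kyn\v{c}l, Pach, and T\'oth~\cite{KPT}, who obtained $l(n)\le4n/3+O(\sqrt n)$. Cs\'oka et al.~\cite{CBKL} lowered this to $(4-2\sqrt2)n+o(n)$. In their point sets, every separated bichromatic or monochromatic matching has at most $(2-\sqrt2)n+o(n)$ edges. They also gave upper bounds for unbalanced sets with $N/3\le r\le2N/3$.

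The lower bound $l(n)\ge n$ was raised to $n+\Omega(\sqrt{n/\log n})$ in~\cite{KPT}, and to $n+\Omega(\sqrt n)$ by Hajnal and M\'esz\'aros (see~\cite{Mes}). Mulzer and Valtr~\cite{MV} then found separated matchings of both kinds with $(1/2+\eps)n$ edges, so that $l(n)\ge(1+\eps)n$. Their $\eps>0$ is an absolute but tiny constant. To our knowledge, the bounds of~\cite{MV} and~\cite{CBKL} are the best ones to date; see also the recent account of Soukup~\cite{Sou}.

\subsection{Our results}

Set
\[
f(r,b)=r+b-\sqrt{r^2+b^2},\qquad
g(r,b)=\begin{cases}
r+b-\sqrt{2rb},&\text{if }1/2\le r/b\le2,\\
\max\{r,b\}/2,&\text{otherwise.}
\end{cases}
\]
Note that $f(n,n)=g(n,n)=(2-\sqrt2)n$. Our main result holds for all $r$ and $b$, with no error term.

\begin{theorem}\label{thm:main}
Every convex point set with $r$ red and $b$ blue points has a separated bichromatic matching with at least $f(r,b)$ edges.
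\end{theorem}

Combining this with Lemma~\ref{lem:path} and with the upper bound of~\cite{CBKL} (or Theorem~\ref{thm:upper} below) answers the question of Erd\H{o}s.

\begin{theorem}\label{thm:path}
Every convex point set with $r$ red and $b$ blue points has an alternating path with at least $2f(r,b)$ vertices. In particular,
\[
(4-2\sqrt2)n\le l(n)\le(4-2\sqrt2)n+o(n).
\]
\end{theorem}

The monochromatic counterpart is as follows.

\begin{theorem}\label{thm:mono}
Every convex point set with $r$ red and $b$ blue points has a separated monochromatic matching with at least $g(r,b)-1$ edges. This matching covers at least $(2-\sqrt2)N-2$ points.
\end{theorem}

All three bounds are asymptotically tight over the whole range of $r$ and $b$.

\begin{theorem}\label{thm:upper}
For every $\eps>0$, there is an $N_0$ such that for all $r,b\ge1$ with $N=r+b\ge N_0$, there are convex point sets $P$ and $P'$, each with $r$ red and $b$ blue points, with the following properties.
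\begin{enumerate}
\item[(i)] In $P$, every separated bichromatic matching has at most $f(r,b)+\eps N$ edges, and every alternating path has at most $2f(r,b)+\eps N$ vertices.
\item[(ii)] In $P'$, every separated monochromatic matching has at most $g(r,b)+\eps N$ edges.
\end{enumerate}
\end{theorem}

The construction for Theorem~\ref{thm:upper} is that of Cs\'oka et al.~\cite{CBKL}, with parameters adapted to $r$ and $b$. We include it to show that the lower bounds are sharp, and we claim no novelty where it overlaps with their bounds.

Our lower bounds build on two ideas from~\cite{MV}: averaging over a partition of the edges into parallel matchings, and tuning a scale parameter until the point set looks partly pure and partly mixed. The new step is to discard a carefully chosen set of edges, so that the others fit into far fewer separated matchings. These edges are selected by a bounded counter that runs around $P$. The counter itself is a known object. It is the finite-capacity carrier of the box--ball system~\cite{TM}, and the comparison of consecutive capacities in Proposition~\ref{prop:compare} is also familiar from that theory~\cite{MSSS}.

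\subsection{Consequences for finite words}

Reading the endpoints of a separated matching in the order~\eqref{eq:nested} gives an antipalindrome in the bichromatic case, and a palindrome in the monochromatic case. Thus, Theorems~\ref{thm:main} and~\ref{thm:mono} yield the following, where the constant $2-\sqrt2$ is optimal by~\cite{CBKL}.

\begin{theorem}
Every binary circular word of length $N$ has a palindromic subsequence of length at least $(2-\sqrt2)N-2$. If the word has as many zeros as ones, then it also has an antipalindromic subsequence of length at least $(2-\sqrt2)N$.
\end{theorem}

Our method also applies to common subsequences of different words.

\begin{theorem}\label{thm:lcs}
For every $\eps>0$, there are constants $A$ and $N_0$ such that for $N\ge N_0$, every set of more than $2^{(\log N)^A}$ binary words of length $N$ contains two distinct words with a common subsequence of length at least $(2-\sqrt2-\eps)N$.
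\end{theorem}

A set of binary words of length $N$ \emph{corrects a fraction $p$ of deletions} if no two of its words have a common subsequence of length at least $(1-p)N$. The \emph{zero-rate threshold} is the supremum of all $p$ for which such sets of size $2^{\Omega(N)}$ exist for infinitely many $N$. Bukh, Guruswami, and H{\aa}stad~\cite{BGH} proved that the threshold is at least $\sqrt2-1$. Guruswami, He, and Li~\cite{GHL} proved that it is at most $1/2-10^{-40}$. By Theorem~\ref{thm:lcs}, it equals $\sqrt2-1$.

\section{Existence of optimal separated bichromatic matchings}\label{sec:bi}

This section proves Theorem~\ref{thm:main}.

\subsection{Counters}

Put $c_i=1$ if $p_i$ is red, and $c_i=-1$ if $p_i$ is blue. For an integer $k\ge0$, a \emph{$k$-counter} is a sequence $H$ with values in $\{0,\dots,k\}$ such that
\[
H_i=\min\bigl\{k,\max\{0,H_{i-1}+c_i\}\bigr\}\qquad\text{for all }i.
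\]
The same definition applies to a finite word $c_1\dots c_n$, with an arbitrary starting value $H_0$. We call $p_i$ \emph{idle} if $H_i=H_{i-1}$, and \emph{active} otherwise. At an idle red point the counter stays at $k$, and at an idle blue point it stays at $0$. The \emph{level} of an active point $p_i$ is $\max\{H_{i-1},H_i\}\in\{1,\dots,k\}$.

A counter for $P$ is \emph{periodic} if $H_{i+N}=H_i$ for all $i$. A periodic $k$-counter exists for every $k$, because the map $H_0\mapsto H_N$ is a nondecreasing map of $\{0,\dots,k\}$ to itself and so has a fixed point. During one period, a periodic counter moves from $z-1$ to $z$ as often as from $z$ to $z-1$. Thus, $P$ has the same number $a_z$ of red and of blue active points of level $z$. We write $a=a_1+\dots+a_k$. Clearly, $a\le\min\{r,b\}$.

\begin{proposition}\label{prop:compare}
Let $k\ge1$, let $H$ be a $k$-counter and $H'$ a $(k-1)$-counter, and set $D=H-H'$. If $D_{i-1}\in\{0,1\}$, then one of the following holds.
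\begin{enumerate}
\item[(i)] $D_i=D_{i-1}$, and $p_i$ is active for both counters or idle for both.
\item[(ii)] $p_i$ is red and idle for $H'$, $H$ moves from $k-1$ to $k$, and $D$ moves from $0$ to $1$.
\item[(iii)] $p_i$ is blue and idle for $H'$, $H$ moves from $1$ to $0$, and $D$ moves from $1$ to $0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $p_i$ be red. If $D_{i-1}=1$, then both counters are at their maximum or neither is, and (i) holds. If $D_{i-1}=0$, then (ii) holds when $H_{i-1}=k-1$, and (i) holds otherwise. The blue case is symmetric.
\end{proof}

By varying $k$, we can bring $a$ close to any prescribed value.

\begin{lemma}\label{lem:choose}
For every real $\lambda$ with $0<\lambda\le\min\{r,b\}$, there are $k\ge1$ and a periodic $k$-counter with $0\le a-\lambda\le\min\{a_1,a_k\}$.
\end{lemma}

\begin{proof}
A periodic $N$-counter cannot take both values $0$ and $N$, since $r<N$. So one of the colors has no idle points, and $a=\min\{r,b\}\ge\lambda$. Let $k$ be the smallest integer for which some periodic $k$-counter $H$ has $a\ge\lambda$. Then $k\ge1$.

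The set $\{H_0-1,H_0\}\cap\{0,\dots,k-1\}$ is nonempty. By Proposition~\ref{prop:compare}, running a $(k-1)$-counter for one period maps this set to itself. The map is nondecreasing, so it has a fixed point. This gives a periodic $(k-1)$-counter $H'$ with $H-H'\in\{0,1\}$ everywhere.

Let $a'$ be the number of active points of each color for $H'$. By the choice of $k$, we have $a'<\lambda$. A point that is active for $H$ but not for $H'$ is red of level $k$ or blue of level $1$. Counting red points gives $a-a'\le a_k$, and counting blue points gives $a-a'\le a_1$.
\end{proof}

\subsection{Corners and separated matchings}

Let $\Phi$ be an integer-valued function of two integer arguments that is nondecreasing in each of them. We say that $(i,j)$ is a \emph{corner} of $\Phi$ with \emph{label} $m$ if
\[
\Phi(i-1,j)=\Phi(i,j-1)=m<\Phi(i,j).
\]

\begin{lemma}\label{lem:corner}
If $(i,j)$ and $(i',j')$ are distinct corners with the same label, then $(i-i')(j-j')<0$.
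\end{lemma}

\begin{proof}
Otherwise, we may assume that $i\le i'$ and $j\le j'$. If $i<i'$, then the label of $(i',j')$ is $\Phi(i'-1,j')\ge\Phi(i,j)$, which exceeds the label of $(i,j)$. If $j<j'$, the same follows from $\Phi(i',j'-1)\ge\Phi(i,j)$.
\end{proof}

\begin{lemma}\label{lem:partition}
Suppose in addition that $\Phi$ is symmetric and that $\Phi(s+N,t)=\Phi(s,t)+T$ for all $s,t\in\Z$, where $T\ge1$. Then the edges $p_ip_j$ for which $(i,j)$ is a corner can be partitioned into at most $T$ separated matchings.
\end{lemma}

\begin{proof}
Each edge is represented by infinitely many pairs $(i,j)$ with $i<j<i+N$. These pairs form a single orbit of the map $(i,j)\mapsto(j,i+N)$. This map and its inverse send corners to corners, and the map raises the label by $T$. Thus, each of our edges has exactly one representative with label in $\{0,\dots,T-1\}$. By Lemma~\ref{lem:corner}, the representatives with a given label satisfy~\eqref{eq:nested} when sorted by their first entry.
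\end{proof}

\subsection{Taking advantage of counters}\label{sec:clocks}

Fix a $k$-counter $H$ with $k\ge1$. We define two nondecreasing sequences $X$ and $Y$. Set $X_0=H_0$ and $Y_0=0$, and let
\[
X_i-X_{i-1}=\begin{cases}1,&p_i\text{ red or idle},\\0,&\text{otherwise},\end{cases}
\qquad
Y_i-Y_{i-1}=\begin{cases}1,&p_i\text{ blue or idle},\\0,&\text{otherwise}.\end{cases}
\]
Then
\begin{equation}\label{eq:XY}
X_i-Y_i=H_i\qquad\text{for all }i.
\end{equation}
If $H$ is periodic, then $X$ and $Y$ both grow by $N-a$ in each period.

We call an edge between a red point and a blue point \emph{good}, unless both points are active and the red point has a smaller level than the blue point.

\begin{lemma}\label{lem:good}
If $H$ is periodic, then the good edges can be partitioned into at most $N-a$ separated bichromatic matchings.
\end{lemma}

\begin{proof}
The function
\[
\Phi(s,t)=\max\{X_s+Y_t,\;Y_s+X_t\}
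\]
satisfies the assumptions of Lemma~\ref{lem:partition} with $T=N-a$. By~\eqref{eq:XY}, the maximum is attained by the first term whenever $H_s\ge H_t$.

Let $p_ip_j$ be good, with $p_i$ red and $p_j$ blue. We claim that
\[
H_{i-1}\ge H_j\qquad\text{and}\qquad H_i\ge H_{j-1}.
\]
If $p_i$ is idle, then both left-hand sides equal $k$. If $p_j$ is idle, then both right-hand sides equal $0$. Otherwise, the points have levels $z\ge z'$, and the two inequalities read $z-1\ge z'-1$ and $z\ge z'$.

It follows that $\Phi(i-1,j)=X_{i-1}+Y_j$ and $\Phi(i,j-1)=X_i+Y_{j-1}$. As $p_i$ is red and $p_j$ is blue, both values equal $X_i+Y_j-1$. On the other hand, $\Phi(i,j)\ge X_i+Y_j$. So $(i,j)$ is a corner, and Lemma~\ref{lem:partition} applies.
\end{proof}

\subsection{Putting it together}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Set $\lambda=f(r,b)=N-\sqrt{r^2+b^2}$. Then $0<\lambda\le\min\{r,b\}$. From $(N-\lambda)^2=N^2-2rb$, we get
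\begin{equation}\label{eq:lambda}
rb+\lambda^2/2=\lambda N .
\end{equation}
Take the counter from Lemma~\ref{lem:choose}. The number of good edges is
\begin{align*}
rb-\sum_{z<z'}a_za_{z'}
&=rb-\frac{a^2}{2}+\frac12\sum_{z=1}^ka_z^2.\\
\intertext{Since $a_k\ge a-\lambda\ge0$, this is}
&\ge rb-\frac{a^2}{2}+\frac{(a-\lambda)^2}{2}
=rb+\frac{\lambda^2}{2}-\lambda a
=\lambda(N-a),
\end{align*}
where the last step uses~\eqref{eq:lambda}. Hence, one of the at most $N-a$ matchings of Lemma~\ref{lem:good} has at least $\lambda$ edges.
\end{proof}

\section{Existence of optimal separated monochromatic matchings}\label{sec:mono}

We now prove Theorem~\ref{thm:mono}. Let $H$, $X$, and $Y$ be as in Section~\ref{sec:clocks}, and set
\[
\Psi(s,t)=\max\{X_s+X_t,\;Y_s+Y_t+k\}.
\]
An ordered pair $(p_i,p_j)$ of points of the same color, possibly equal, is \emph{good} if one of the following holds:
\begin{itemize}
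\item at least one of the two points is idle;
\item both are red and active, and their levels add up to at least $k+1$;
\item both are blue and active, and their levels add up to at most $k+1$.
\end{itemize}
The next lemma does not require $H$ to be periodic.

\begin{lemma}\label{lem:goodmono}
If $(p_i,p_j)$ is good, then $(i,j)$ is a corner of $\Psi$. Its label is $X_i+X_j-1$ if the points are red, and $Y_i+Y_j+k-1$ if they are blue.
\end{lemma}

\begin{proof}
By~\eqref{eq:XY}, the maximum in $\Psi(s,t)$ is attained by the first term if $H_s+H_t\ge k$, and by the second term if $H_s+H_t\le k$. Consider the two sums $H_{i-1}+H_j$ and $H_i+H_{j-1}$. If both points are active, with levels $z$ and $z'$, then both sums equal $z+z'-1$. If one point is idle, then both sums contain the term $k$ in the red case, and the term $0$ in the blue case.

Thus, for a good red pair, both sums are at least $k$, and
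\[
\Psi(i-1,j)=\Psi(i,j-1)=X_i+X_j-1<\Psi(i,j).
\]
For a good blue pair, both sums are at most $k$, and
\[
\Psi(i-1,j)=\Psi(i,j-1)=Y_i+Y_j+k-1<\Psi(i,j).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mono}]
We may assume that $r\ge b$. If $r>2b$, the red points alone give a separated matching with $\lfloor r/2\rfloor$ edges. So let $r\le2b$, and set $\lambda=N-\sqrt{2rb}$. Then $0<\lambda\le b$ and $r^2+b^2+\lambda^2=2\lambda N$. For the counter from Lemma~\ref{lem:choose}, the number of good ordered pairs is
\begin{align*}
r^2+b^2-\sum_{z+z'\ne k+1}a_za_{z'}
&\ge r^2+b^2-a^2+a_1a_k\\
&\ge r^2+b^2-a^2+(a-\lambda)^2=2\lambda(N-a).
\end{align*}
At most $N$ of these pairs consist of two equal points. The others give at least $\lambda(N-a)-N/2$ edges. By Lemmas~\ref{lem:goodmono} and~\ref{lem:partition}, these edges split into at most $N-a$ separated matchings. Since $N-a\ge N/2$, one of them has at least $\lambda-1$ edges.

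Finally, $g(r,b)\ge(1-1/\sqrt2)N$. This follows from $2rb\le N^2/2$ if $r\le2b$, and from $r/2>N/3$ otherwise.
\end{proof}

\section{Point sets without larger separated matchings}\label{sec:upper}

We prove both parts of Theorem~\ref{thm:upper} together. For a color $c$, let $c^*$ be the color that $c$ may be matched to. This is the other color in part~(i), and $c$ itself in part~(ii). Set $\rho_\red=r/N$ and $\rho_\blue=b/N$. In this section, $\lambda=f(r,b)/N$ in part~(i) and $\lambda=g(r,b)/N$ in part~(ii).

\subsection{The construction}

The circle will be divided into red \emph{zones} and blue \emph{zones}. The zones of color $c$ take up a fraction $\theta_c$ of the circle, and inside them the other color has density $\gamma_c$. In the analysis, they are charged a price $\beta_c$ per unit of length. Colors with $\theta_c=0$ have no zones and are left out of the following conditions.

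\begin{proposition}\label{prop:param}
There are $\theta_c,\gamma_c,\beta_c\in[0,1]$ such that
\begin{enumerate}
\item[(a)] $\theta_\red+\theta_\blue=1$, and each color $c$ has overall density $\rho_c$;
\item[(b)] $\sum_c\theta_c\beta_c=\lambda$;
\item[(c)] $\gamma_c\le\beta_c\le1-\gamma_c$ and $1-\beta_c/(1-\gamma_c)=\lambda/\rho_{c^*}$ for each $c$.
\end{enumerate}
\end{proposition}

\begin{proof}
In part~(ii) with $r>2b$, take $\theta_\red=1$, $\gamma_\red=\rho_\blue$, and $\beta_\red=\lambda=\rho_\red/2$. The case $b>2r$ is symmetric. In all other cases, we have $0<\lambda\le\min\{\rho_\red,\rho_\blue\}$ and $\sum_c\rho_c\rho_{c^*}=2\lambda-\lambda^2$. Set
\[
\beta_c=\gamma_c=\frac{\rho_{c^*}-\lambda}{2\rho_{c^*}-\lambda},\qquad
\theta_c=\frac{(\rho_c-\lambda)(2\rho_{c^*}-\lambda)}{\lambda}.
\]
Then (c) is immediate, and
\[
\sum_c\theta_c=\frac{2(2\lambda-\lambda^2)-3\lambda+2\lambda^2}{\lambda}=1.
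\]
Moreover, $\theta_c(1-2\beta_c)=\rho_c-\lambda$, and summing this over both colors gives (b). The overall density of $c$ is $\theta_c(1-2\beta_c)+\sum_{d}\theta_d\beta_d=\rho_c$.
\end{proof}

Fix an integer $s\ge2$, and cut a circle of circumference $1$ into arcs $L_1,\dots,L_s$ of length $1/s$. We subdivide $L_i$ in four steps.
\begin{enumerate}
\item Cut $L_i$ into $s^i$ \emph{periods} of length $\Delta_i=s^{-i-1}$.
\item Cut each period into a red zone of length $\theta_\red\Delta_i$ and a blue zone of length $\theta_\blue\Delta_i$.
\item Cut each zone into $s^{2s+1-2i}$ equal \emph{cells}. A cell has length at most $\delta_i=s^{i-2s-2}$.
\item Cut each cell of a zone of color $c$ into two \emph{pieces}. The first piece has color $c$ and relative length $1-\gamma_c$, and the second piece has the other color.
\end{enumerate}
Thus, $L_i$ has at most $2s^i$ zones and at most $4s^{2s+1-i}$ pieces.

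Place $N$ equally spaced points on the circle, and give each point the color of its piece. The number of points of a given color in an arc is $N$ times the length of that color in the arc, up to an error of $O_s(1)$. In particular, recoloring $O_s(1)$ points gives exactly $r$ red points. This changes the size of a largest separated matching and the number of runs by $O_s(1)$, so we may analyze the set before recoloring.

\subsection{Bounding matchings and paths}

Consider a separated matching in which every edge joins some color $c$ to $c^*$. As we go through its edges in the order~\eqref{eq:nested}, the two endpoints move monotonically along two disjoint arcs, the \emph{sides} of the matching. A group of consecutive edges \emph{spans} one subarc of each side, and disjoint groups span disjoint subarcs. The \emph{weight} of a group is its number of edges divided by $N$. We will add up only $O_s(1)$ estimates, so we omit their rounding errors of $O_s(1/N)$.

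\begin{lemma}\label{lem:group}
Let $i<j$. A group that spans arcs $I\subseteq L_j$ and $J\subseteq L_i$ has weight at most $\lambda(|I|+|J|)+9/s^2$.
\end{lemma}

\begin{proof}
Split the group whenever the endpoint in $J$ enters a new zone or the endpoint in $I$ enters a new piece. This gives at most $2s^i+4s^{2s+1-j}$ subgroups. Consider a subgroup of weight $m$ that spans an arc $I'$ in a piece and an arc $J'$ in a zone of color $c$.

If the piece does not have color $c^*$, then the endpoints in $J'$ do not have color $c$. Hence,
\[
m\le\gamma_c|J'|+\delta_i\le\beta_c|J'|+\delta_i.
\]
If the piece has color $c^*$, then $m\le|I'|$ and $m\le(1-\gamma_c)|J'|+\delta_i$. By~(c), a convex combination of these two bounds gives
\[
m\le\frac{\lambda}{\rho_{c^*}}|I'|+\beta_c|J'|+\delta_i .
\]

The subgroups that belong to one zone together span an arc $I''\subseteq I$. By~(a), the color $c^*$ has length at most $\rho_{c^*}|I''|+\Delta_j$ in $I''$. Since $\lambda\le\rho_{c^*}$, the terms $(\lambda/\rho_{c^*})|I'|$ for this zone add up to at most $\lambda|I''|+\Delta_j$. By~(b), the terms $\beta_c|J'|$ for all zones together add up to at most $\lambda|J|+\Delta_i$. So the weight of the group exceeds $\lambda(|I|+|J|)$ by at most
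\[
(2s^i+4s^{2s+1-j})\delta_i+2s^i\Delta_j+\Delta_i\le(2+4+2+1)/s^2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Split the matching whenever one of the endpoints enters a new arc $L_i$. This gives at most $s+1$ groups. At most two arcs $L_i$ meet both sides, so the edges with both endpoints in the same $L_i$ have total weight at most $1/s$. Lemma~\ref{lem:group} applies to all other groups. Altogether, the matching has at most $(\lambda+19/s)N+O_s(1)$ edges.

For alternating paths, we use an argument of~\cite{KPT}. Let $Q$ be the vertex set of such a path, and select every other edge of the path. Discard the selected edges that join two neighbors in the cyclic order of $Q$. Each of them accounts for a different color change of $P$, so we lose $O_s(1)$ edges. Each remaining edge has points of $Q$ on both sides, and therefore it separates the earlier vertices of the path from the later ones. Hence, the remaining edges form a separated bichromatic matching, and $|Q|\le2(\lambda+19/s)N+O_s(1)$.

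The theorem follows by choosing first $s$ and then $N_0$ large enough.
\end{proof}

\section{Existence of long common subsequences}\label{sec:lcs}

In this section, we prove Theorem~\ref{thm:lcs}. As in Guruswami, He, and Li~\cite{GHL}, a regularity argument and the pigeonhole principle provide two words with the same local statistics. We then match these words using Lemma~\ref{lem:goodmono}.

We call the two letters red ($1$) and blue ($-1$), and a \emph{factor} is a sequence of consecutive letters. The integer $L$ is large in terms of $\eps$, and $N$ is large in terms of $L$. The constants in the $O$-notation are absolute, and logarithms are natural.

\subsection{Words with uniform statistics}

First, we show that the number of idle letters hardly depends on the starting value or on the reading direction.

\begin{lemma}\label{lem:idle}
Let $H$ be a $k$-counter for $c_1\dots c_n$, and let $G_0,\dots,G_n\in[0,k]$ be real numbers. The number of idle letters is at most
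\[
k+\sum_{i=1}^n|c_i-(G_i-G_{i-1})| .
\]
In particular, the numbers of idle letters of two $k$-counters, each for the word or for its reversal, differ by at most $k$.
\end{lemma}

\begin{proof}
Let $\iota_i=1$ if the $i$th letter is idle, and $\iota_i=0$ otherwise. We have
\[
|c_i-(G_i-G_{i-1})|\ge\iota_i+|H_i-G_i|-|H_{i-1}-G_{i-1}| .
\]
For an active letter, this is the triangle inequality. For an idle letter, the right-hand side equals $1-c_i(G_i-G_{i-1})$. Summing over $i$ proves the bound.

For the second statement, take $G=H'$ if $H'$ is another counter for the word, and $G_i=k-H'_{n-i}$ if $H'$ is a counter for its reversal. In both cases, the sum is the number of idle letters of $H'$.
\end{proof}

\begin{lemma}\label{lem:uniform}
Let $u$ and $v$ be words of length $n=L^3w$, each with a $k$-counter, where $w$ is an integer and $1\le k\le4w$. Let $\rho\in[0,1]$ and $\eta\in[0,1/2]$. Suppose that every factor of $u$ or $v$, of any length $\ell$, has $\rho\ell$ red letters and $(1-2\eta)\ell$ idle letters, up to errors of at most $3w$. Then $u$ and $v$ have a common subsequence of length at least
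\[
\left(\frac{1/2-\eta^2}{1-\eta}-O(1/L)\right)n .
\]
\end{lemma}

\begin{proof}
Write $u$ followed by the reversal of $v$, so that the $j$th letter of $v$ has position $2n+1-j$. Take a $k$-counter for this word. By Lemma~\ref{lem:idle}, a factor of length $\ell$ still has $(1-2\eta)\ell+O(w)$ idle letters. Its numbers of active red and active blue letters differ by at most $k$, so both are $\eta\ell+O(w)$.

It follows that $X_i$ and $Y_i$ both equal $(1-\eta)i+O(w)$. By Lemma~\ref{lem:goodmono}, a good pair formed by the $i$th letter of $u$ and the $j$th letter of $v$ has label
\begin{equation}\label{eq:label}
(1-\eta)(2n+i-j)+O(w).
\end{equation}
By Lemma~\ref{lem:corner}, the pairs of this kind with a given label form a common subsequence of $u$ and $v$.

Cut $u$ and $v$ into factors $U_1,\dots,U_{L^2}$ and $V_1,\dots,V_{L^2}$ of length $Lw$. We count the good pairs between $U_x$ and $V_y$. Since $\rho^2+(1-\rho)^2\ge1/2$, at least $(1/2-O(1/L))L^2w^2$ pairs have equal colors. Let $a_z$ and $a'_z$ be the numbers of active red letters of level $z$ in $U_x$ and in $V_y$. The corresponding numbers of blue letters are at most $a_z+1$ and $a'_z+1$. So the number of equally colored pairs that are not good is at most
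\[
\sum_{z+z'\ne k+1}(a_z+1)(a'_{z'}+1)\le\Bigl(k+\sum_za_z\Bigr)\Bigl(k+\sum_za'_z\Bigr)=(\eta^2+O(1/L))L^2w^2 .
\]
Hence, there are at least $(1/2-\eta^2-O(1/L))L^2w^2$ good pairs between $U_x$ and $V_y$.

There are $2L^3-L$ choices of $(x,y)$ with $|x-y|\le L$. All good pairs for these choices have $|i-j|\le(L+1)Lw$. By~\eqref{eq:label}, they use at most $2(1-\eta+O(1/L))L^2w$ labels. The most frequent label gives the required subsequence.
\end{proof}

\subsection{Regular blocks}

Set $R=\lceil L^8\log\log N\rceil$ and $B=L^{3R}$. In every given word, replace each letter by $B$ copies of itself, which gives words of length $N'=BN$. A common subsequence of length $m$ of two new words yields one of length at least $m/B$ of the original words. Indeed, if we keep the matched pairs with numbers $1,B+1,2B+1,\dots$, then no two of them use copies of the same letter. So it suffices to consider the new words. All their runs have length at least $L$.

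Fix such a word, and let $H^k$ be its $k$-counter with starting value $0$. The \emph{depth} of a letter is the least $k$ for which it is active in $H^k$, or $\infty$ if there is no such $k$. Finite depths are at most $N'$. By Proposition~\ref{prop:compare}, a letter is idle in $H^k$ exactly if its depth exceeds $k$. The same proposition shows that the letters of depth $k$ alternate in color, and that $H^k$ travels between $0$ and $k$ from each of them to the next. So there is at most one such letter per run, and any two are at distance at least $k$. Thus, a factor of length $n$ has at most $n/\max\{k,L\}+2$ letters of depth $k$.

Define the \emph{grid values} by $k_0=0$ and $k_{t+1}=k_t+\max\{1,\lfloor k_t/L\rfloor\}$. Then a factor of length $n$ has at most
\begin{equation}\label{eq:jump}
n/L+2k_{t+1}
\end{equation}
letters with depth in $(k_t,k_{t+1}]$. The \emph{class} of a letter consists of its color and of the interval $(k_t,k_{t+1}]$ that contains its depth, with $\infty$ treated separately. There are $O(L\log N')\le(\log N)^2$ classes.

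For $j=0,\dots,R$, cut the word into $L^{3j}$ equal parts. Let $h_j$ be the entropy of the class of a uniformly random letter, conditioned on its part. Then
\[
2\log\log N\ge h_0\ge h_1\ge\dots\ge h_R\ge0,
\]
so $h_j-h_{j+1}\le2L^{-8}$ for some $j<R$. Fix such a $j$. We call the parts for $j$ \emph{blocks} and the parts for $j+1$ \emph{subblocks}, and we denote their lengths by $n=L^3w$ and $w$.

The difference $h_j-h_{j+1}$ is the average Kullback--Leibler divergence of the class distribution of a subblock from that of its block. By the inequalities of Pinsker and Jensen, the average total variation distance between these distributions is at most $L^{-4}$. A block is \emph{regular} if the average of this distance over its own subblocks is at most $L^{-3}$. By Markov's inequality, at most a fraction $1/L$ of the blocks are not regular.

Suppose that a set $\mathcal S$ of classes has density $\sigma$ in a regular block. Then
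\begin{equation}\label{eq:regular}
\sum_{\text{subblocks }W}\bigl|\#\{\text{letters of }W\text{ with class in }\mathcal S\}-\sigma w\bigr|\le w,
\end{equation}
where the sum is over the subblocks of this block. Consequently, a factor of the block of length $\ell$ has $\sigma\ell$ such letters, up to an error of at most $3w$. This applies to the red letters and, for every grid value $k$, to the idle letters of $H^k$.

\begin{lemma}\label{lem:block}
Suppose that a regular block has red density $\rho\in[0.4,0.6]$. Then there is a grid value $k$ with $1\le k\le4w$ such that the idle letters of $H^k$ have density $\sqrt2-1+O(1/L)$ in the block.
\end{lemma}

\begin{proof}
There is a grid value $k'\in[2w,4w]$. Let $S_i$ be the sum of the first $i$ letters of the block, and let $\hat S$ interpolate $S$ linearly between the ends of the subblocks. Then $|S_i-\hat S_i|\le w$, so we can apply Lemma~\ref{lem:idle} to $H^{k'}$ with $G=w+S-\hat S$. The sum in that lemma equals $\sum_W|\sum_{i\in W}c_i|$, which is at most $|2\rho-1|n+2w$ by~\eqref{eq:regular}. Thus, $H^{k'}$ has at most $0.2n+6w<(\sqrt2-1)n$ idle letters in the block.

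Let $k$ be the least grid value for which the density of idle letters in the block is at most $\sqrt2-1$. Then $1\le k\le k'$. By~\eqref{eq:jump}, this density is within $O(1/L)$ of the density for the preceding grid value, which exceeds $\sqrt2-1$.
\end{proof}

\subsection{Putting it together}

\begin{proof}[Proof of Theorem~\ref{thm:lcs}]
The \emph{signature} of a word consists of $j$ and of the following data for each block:
\begin{itemize}
\item whether the block is regular, and its number of red letters;
\item if Lemma~\ref{lem:block} applies, the value $k$ and the number of idle letters of $H^k$ in the block.
\end{itemize}
There are at most $B\le L^3(\log N)^{3L^8\log L}$ blocks. So the number of signatures is at most $(N')^{O(B)}\le2^{(\log N)^A}$, for some $A$ that depends only on $L$. Hence, two of our words have the same signature.

We match these two words block by block, skipping the blocks that are not regular. If the red density of a block lies outside $[0.4,0.6]$, then the majority color gives a common subsequence of length at least $0.6n>(2-\sqrt2)n$. Otherwise, Lemma~\ref{lem:uniform} applies with $\eta=1-1/\sqrt2+O(1/L)$, and then
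\[
\frac{1/2-\eta^2}{1-\eta}=2-\sqrt2+O(1/L).
\]
In total, we obtain a common subsequence of length at least $(2-\sqrt2-O(1/L))N'$. For $L$ large enough, this proves the theorem.
\end{proof}

\section{Conclusion}

We have determined the leading term for alternating paths and for separated bichromatic and monochromatic matchings in convex position, for every ratio of the two colors. The order of growth of $l(n)-(4-2\sqrt2)n$ remains open; we show only that this difference is nonnegative and $o(n)$. Our argument relies on the cyclic order of the points, so it does not address alternating paths in general position. It would also be interesting to know whether a counter with several coordinates gives optimal bounds for words over larger alphabets.

\end{document}
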